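# The Ricci iteration on an arbitrary Fano manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ricci iteration $\operatorname{Ric}\omega_{k+1}=\omega_k$ on a Fano manifold without assuming that a Kähler–Einstein metric exists. We prove analogues of Perelman's diameter and Ricci potential estimates, averaged over the steps. On a K-semistable manifold the whole sequence converges to the Kähler–Einstein metric of the K-polystable degeneration. On a K-unstable manifold it approaches, outside a set of steps of density zero, $\mathbb Q$-Fano varieties on which the iteration is recurrent modulo automorphisms and drifts along a destabilizing vector field. Finally, every toric Fano manifold carries a Kähler metric with $\operatorname{Ric}\omega=g^*\omega$ for an automorphism $g$.

## 1. Introduction

Let $X$ be a Fano manifold of dimension $n$ and $\omega_0\in 2\pi c_1(X)$ a Kähler form. The Calabi–Yau theorem defines Rubinstein's *Ricci iteration*
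$$\operatorname{Ric}\omega_{k+1}=\omega_k,\qquad \omega_k\in 2\pi c_1(X).$$

### Previous results

Rubinstein [Ru] proved convergence under a hypothesis on the $\alpha$-invariant. Berman, Boucksom, Eyssidieux, Guedj and Zeriahi [BBEGZ] proved it when the Mabuchi functional is proper. Darvas and Rubinstein [DR] showed that if $X$ has a Kähler–Einstein (KE) metric, then $h_k^*\omega_k$ converges smoothly to one for suitable automorphisms $h_k$. Hunter [Hu] proved the analogue for convex bodies with barycenter at the origin. Keller [Ke] treated an iteration modified by the soliton vector field, and Zhang [Zh] an iteration towards constant scalar curvature metrics.

In all these results the iteration has a fixed point. Darvas and Rubinstein point out that there is no a priori control of the diameter along the iteration.

Much more is known for the Kähler–Ricci flow. Perelman bounded the diameter and the Ricci potential on every Fano manifold [ST], and the flow converges to a singular soliton, as Hamilton and Tian conjectured [Ba, CW]. Those proofs use Perelman's entropy, for which no discrete analogue is known. We replace it by an averaging argument and ergodic theory.

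### Notation

Put $dd^c=i\partial\bar\partial$, $V=\int\omega_0^n$ and $\mu_k=\omega_k^n/V$. We identify a metric $\phi$ on $-K_X$ with a volume form $e^{-\phi}$. Define $\phi_k$ by $dd^c\phi_k=\omega_k$ and $\int e^{-\phi_k}=1$. The iteration then reads $\mu_{k+1}=e^{-\phi_k}$.

For $k\ge1$, the function $u_k=\phi_k-\phi_{k-1}$ is the Ricci potential of $\omega_k$:
$$\operatorname{Ric}\omega_k+dd^cu_k=\omega_k,\qquad \mu_{k+1}=e^{-u_k}\mu_k .$$
Let $d_k=\operatorname{diam}(X,\omega_k)$. The Monge–Ampère energy $E$ is defined by
$$E(\phi)-E(\psi)=\frac1{(n+1)V}\sum_{p=0}^n\int(\phi-\psi)\,(dd^c\phi)^p\wedge(dd^c\psi)^{n-p}.$$
It is $1$-Lipschitz for the sup norm.

### Results

**Theorem A.** *For every Fano manifold and every $\omega_0$ there is $C$ such that*
$$\frac1N\sum_{k=1}^N\left(d_k^2+\|u_k\|_\infty\right)\le C\qquad\text{for all }N\ge 1.$$
*The upper limit as $N\to\infty$ is bounded in terms of $n$ and the $\alpha$-invariant of $X$ alone.*

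An *eternal iteration* on a $\mathbb Q$-Fano variety $Y$ is a sequence $(\psi_j)_{j\in\mathbb Z}$ of continuous plurisubharmonic (psh) metrics on $-K_Y$ such that $\eta_j=dd^c\psi_j$ is Kähler on $Y_{\rm reg}$ and $\eta_{j+1}^n/\int\eta_{j+1}^n=e^{-\psi_j}$. We write $(Y,\eta_j)$ for the metric completion of $(Y_{\rm reg},\eta_j)$.

A *discrete soliton* is an eternal iteration of the form $\psi_j=(g^j)^*\psi_0$ with $g\in\operatorname{Aut}Y$. More generally, a *mean soliton* is an eternal iteration with the following two properties.

* **Drift.** There is a real holomorphic vector field $\xi$, with flow $g_t$, such that $\|\psi_j-g_j^*\psi_0\|_\infty=o(|j|)$ as $j\to\pm\infty$.
* **Recurrence.** There are $j_l\to\infty$ and $h_l\in\operatorname{Aut}Y$ with $\|h_l^*\psi_{j_l}-\psi_0\|_\infty\to0$.

The function $t\mapsto E(g_t^*\psi_0)$ is affine. Its slope is the Futaki invariant $\operatorname{Fut}(\xi)$, and this fixes our sign and normalization.

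**Theorem B.** *Let $X$ and $\omega_0$ be arbitrary.*

1. *If $X$ has a KE metric, then $\omega_k$ itself converges to a KE metric, exponentially fast in every $C^r$ norm.*
2. *If $X$ is K-semistable, then $\sup_kd_k<\infty$ and $\|u_k\|_\infty\to0$. The whole sequence $(X,\omega_k)$ converges in the Gromov–Hausdorff sense to the K-polystable degeneration of $X$ with its KE metric. If $X$ has no KE metric, then $\|\phi_k-\phi_0\|_\infty$ tends to infinity and is $o(k)$.*
3. *If $X$ is K-unstable, then $ck\le\|\phi_k-\phi_0\|_\infty\le Ck$ for large $k$, with $c>0$. Let $\mathcal S$ be the set of spaces $(Y,\eta_0)$ given by mean solitons with $\operatorname{Fut}(\xi)>0$ on $\mathbb Q$-Fano degenerations $Y$ of $X$. For every $\varepsilon>0$, the set*
$$\{k:\ d_{GH}((X,\omega_k),\mathcal S)\ge\varepsilon\}$$
*has density zero.*

The last theorem removes the barycenter hypothesis from the setting of [Hu]. Let $A\subset\mathbb R^n$ be bounded, open and convex, with $0\in A$. The Monge–Ampère iteration is
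$$\det D^2\phi_{k+1}=|A|\,e^{-\phi_k},\qquad \nabla\phi_{k+1}(\mathbb R^n)=A,\qquad \int e^{-\phi_k}dx=1. \tag{1}$$
It starts from a convex function $\phi_0$ with subgradients in $\bar A$. Let $c_k$ be a minimum point of $\phi_k$.

**Theorem C.** *Along (1), $|c_{k+1}-c_k|\le C$ and $c|x|-C\le\phi_k(x+c_k)\le C|x|+C$, with $c,C>0$ independent of $k$. There are $a\in\mathbb R^n$ and a smooth convex function $\phi$ with*
$$\det D^2\phi(x)=|A|\,e^{-\phi(x+a)},\qquad\nabla\phi(\mathbb R^n)=A. \tag{2}$$
*Every toric Fano manifold carries a smooth Kähler form with $\operatorname{Ric}\omega=g^*\omega$ for some $g\in(\mathbb C^*)^n$. On such a manifold, $\sup_k(d_k+\|u_k\|_\infty)<\infty$ for every torus-invariant $\omega_0$.*

The existence statement is a discrete counterpart of the Wang–Zhu theorem [WZ].

**What is not proved.** On a general K-unstable manifold we do not obtain bounds at every step, and we do not show that the mean solitons in Theorem B are discrete solitons. We claim no upper bound for the scalar curvature.

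## 2. Standard facts

Let $\omega=dd^c\phi\in2\pi c_1(X)$ be Kähler, with $\operatorname{Ric}\omega\ge0$, diameter $d$ and normalized volume $\mu$. Put $\Delta=\operatorname{tr}_\omega dd^c$.

**(a) Bishop–Gromov.** $\mu(B(x,r))\ge(r/d)^{2n}$ for $r\le d$.

**(b) Mean value inequality.** If $w\ge0$ and $\Delta w\ge-\kappa w$, then $\sup w\le C(n,\kappa)(1+d)^{2n}\int w\,d\mu$. This follows from (a) and the Li–Yau bound $p_1(x,y)\le C_n/\operatorname{vol}B(x,1)$ for the heat kernel [LY].

**(c) Green function bound** [BM, Theorem 3.2]. If $\Delta f\ge-n$, then $\sup f\le\int f\,d\mu+C_nd^2$.

**(d) Hörmander's inequality.** If $\nu=e^{-\psi}$ is a smooth probability volume form with $dd^c\psi\ge s\omega$ and $s>0$, then $\operatorname{Var}_\nu f\le s^{-1}\int|\bar\partial f|^2_\omega\,d\nu$.

**(e) Holomorphic sections.** For $s\in H^0(X,-mK_X)$ put $\|s\|^2=\int|s|^2e^{-m\phi}d\mu$. Then
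$$\sup|s|^2e^{-m\phi}\le C(n,m)(1+d)^{2n}\|s\|^2,\qquad \sup|\nabla s|\le C(n,m,d)\|s\|.$$
These follow from (b) and the Bochner formula, as in [DS, Proposition 2.1]. An orthonormal basis $(s_a)$ defines the Bergman function $\rho_m=\sum|s_a|^2e^{-m\phi}$ and a rational map $\iota_m$ to a projective space $\mathbb P_m$.

**(f) The Liu–Székelyhidi theorem** [LS, Theorems 1.1 and 1.2], in the form of [DS, §4]. Suppose that a sequence of such metrics converges in the Gromov–Hausdorff sense to a compact space $Z$. After passing to a subsequence, there is $m$ such that:

* $\rho_m$ has a uniform positive lower bound;
* the maps $\iota_m$ are embeddings, and their images converge in the Hilbert scheme to a normal variety $Y\subset\mathbb P_m$;
* the maps $\iota_m$ converge to a homeomorphism $Z\to Y$.

(Convergence as cycles to a normal variety of multiplicity one implies convergence in the Hilbert scheme, by Hironaka's lemma.)

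## 3. Proof of Theorem A

For $k\ge1$ put
$$a_k=\int u_k\,d\mu_k,\qquad e_k=E(\phi_k)-E(\phi_{k-1}).$$
Jensen's inequality gives $a_k\ge0$. In this section $C$ depends only on $n$.

**Lemma 3.1.** *For $k\ge1$,*
$$d_k^2\le C(1+a_k),\qquad u_k\ge-C-n\log(1+a_k).$$

*Proof.* Drop the index $k$, and note that $\operatorname{Ric}\omega>0$. Let $s=1/(1+a)$ and $\nu=Z^{-1}e^{-su}\mu$, where $Z=\int e^{-su}d\mu$. Hölder's inequality gives $Z\le1$. The curvature of $\nu$ is
$$\operatorname{Ric}\omega+s\,dd^cu=(1-s)\operatorname{Ric}\omega+s\omega\ge s\omega.$$

The relative entropy satisfies $\int\log(d\mu/d\nu)\,d\mu=sa+\log Z\le1$. Jensen's inequality on a Borel set $B$ and on its complement therefore gives
$$\mu(B)\log\frac1{\nu(B)}\le1+\log2. \tag{3}$$

Choose $p,q$ at distance $d$. By (a), the balls $B(p,d/3)$ and $B(q,d/3)$ have $\mu$-measure at least $3^{-2n}$. By (3), they have $\nu$-measure at least $c_n>0$. Apply (d) to $f=\operatorname{dist}(p,\cdot)$:
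$$\frac{c_n^2d^2}{9}\le\frac12\iint(f(x)-f(y))^2\,d\nu(x)\,d\nu(y)=\operatorname{Var}_\nu f\le\frac1s=1+a.$$
This is the first estimate.

Since $\Delta u\le n$, we have $\Delta e^{-u}\ge-ne^{-u}$. Hence (b) gives $e^{-u}\le C(1+d)^{2n}\le C(1+a)^n$. ∎

**Lemma 3.2.** *We have $0\le a_k\le e_k$. For $k\ge2$, $\|u_k\|_\infty\le C(1+e_{k-1}+e_k)$.*

*Proof.* Put $t_p=V^{-1}\int u_k\,\omega_k^p\wedge\omega_{k-1}^{n-p}$. Integration by parts gives $t_0\ge\dots\ge t_n=a_k\ge0$. The mean of the $t_p$ is $e_k$, so $a_k\le e_k$ and $t_0\le(n+1)e_k$.

Since $\Delta_{\omega_{k-1}}u_k\ge-n$, fact (c) gives
$$\sup u_k\le t_0+Cd_{k-1}^2\le C(1+e_{k-1}+e_k).$$
The lower bound for $u_k$ is in Lemma 3.1. ∎

*Proof of Theorem A.* By [Ti], there are $\alpha\in(0,1)$ and $M$ such that
$$\int e^{-\alpha(f-\sup f)}e^{-\phi_0}\le M$$
for all $\omega_0$-psh functions $f$. Take $f=\phi_N-\phi_0=\sum_{k\le N}u_k$, and put $\bar e_N=\frac1N\sum_{k\le N}e_k$. The two lemmas and concavity of the logarithm give
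$$f\ge-\ell,\qquad \ell=N\bigl(C+n\log(1+\bar e_N)\bigr).$$
Consequently
$$1=\int e^{-f}e^{-\phi_0}\le e^{\ell}\int e^{-\alpha f}e^{-\phi_0}\le Me^{\ell-\alpha\sup f}.$$
Also $N\bar e_N=E(\phi_N)-E(\phi_0)\le\sup f$. Combining these inequalities,
$$\alpha\bar e_N\le\frac{\log M}N+C+n\log(1+\bar e_N).$$
Thus
$$\sup_N\bar e_N<\infty, \tag{4}$$
and $\limsup\bar e_N\le C(n,\alpha)$. Lemmas 3.1 and 3.2 finish the proof. ∎

## 4. Limits of the iteration

Write $\|\cdot\|_k$, $\rho_{k,m}$ and $\iota_{k,m}$ for the objects of (e) at step $k$, and put $b_k=1+e_{k-1}+e_k+e_{k+1}$. We have
$$\|s\|_{k+1}^2=\int|s|^2e^{-m\phi_k}e^{-mu_{k+1}-u_k}d\mu_k,\qquad \rho_{k,m}=\sup_{s\ne0}\frac{|s|^2e^{-m\phi_k}}{\|s\|_k^2}.$$
So Lemma 3.2 gives, for $k\ge2$,
$$\Bigl|\log\frac{\|s\|_{k+1}}{\|s\|_k}\Bigr|\le C_mb_k,\qquad\Bigl|\log\frac{\rho_{k+1,m}}{\rho_{k,m}}\Bigr|\le C_mb_k. \tag{5}$$

Call a sequence $k_i\to\infty$ *tame* if $\limsup_ie_{k_i+j}<\infty$ for each $j\in\mathbb Z$.

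**Proposition 4.1.** *Every tame sequence has a subsequence for which there are an integer $m$, a $\mathbb Q$-Fano variety $Y\subset\mathbb P_m$ with $\mathcal O(1)=-mK_Y$, and an eternal iteration $(\psi_j)$ on $Y$, such that the following hold for all $j\in\mathbb Z$.*

1. *The manifolds $X_i=\iota_{k_i,m}(X)$ converge to $Y$. Moreover $Y$ is a degeneration of $X$: it is the special fibre of a $\mathbb Q$-Gorenstein family over a smooth pointed curve that is trivial with fibre $X$ away from the point.*
2. *Let $\phi_{FS}=\frac1m\log\sum|s_a|^2$ be the metric induced by $\mathbb P_m$. The graphs of $\phi_{k_i+j}-\phi_{FS}$ over $X_i$ converge, in the Hausdorff sense, to the graph of $\psi_j-\phi_{FS}$ over $Y$.*
3. *$(X,\omega_{k_i+j})\to(Y,\eta_j)$ in the Gromov–Hausdorff sense.*
4. *$e_{k_i+j}\to E(\psi_j)-E(\psi_{j-1})$. If this limit is zero, then $\psi_j=\psi_{j-1}$ and $\eta_j$ is KE.*
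5. *For each $p\ge1$, chosen orthonormal bases of $H^0(X,-pmK_X)$ at step $k_i+j$ converge to an orthonormal basis of $H^0(Y,-pmK_Y)$ for $\psi_j$.*

*Proof.* We pass to diagonal subsequences freely. Constants may depend on $j$ but not on $i$. By Section 3, $d_{k_i+j}$ and $\|u_{k_i+j}\|_\infty$ are bounded. Gromov's compactness theorem and (f), applied at the steps $k_i$, give $m$ and a normal limit $Y$.

Put $f_{i,j}=\phi_{k_i+j}-\phi_{FS}$. This function is bounded for $j=0$ by (e) and (f), and hence for every $j$. By (5), the sections defining $\iota_{k_i,m}$ have bounded norm at step $k_i+j$. By (e), the map $\iota_{k_i,m}$ and the function $f_{i,j}$ are therefore uniformly Lipschitz for $\omega_{k_i+j}$. In particular,
$$\omega_{k_i+j}\ge c\,\omega_{FS}\quad\text{on }X_i. \tag{6}$$

*Step 1: the regular part.* Near a point of $Y_{\rm reg}$, the $X_i$ are holomorphic graphs over a coordinate ball of $Y$, converging to that ball. Choose a homogeneous coordinate that does not vanish there. Write the corresponding section on $X_i$ as $\zeta_i^{-1}(\partial_{z_1}\wedge\dots\wedge\partial_{z_n})^{\otimes m}$.

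Since $f_{i,0}$ is bounded, $|\zeta_i|^{2/m}$ is uniformly comparable to the density of $e^{-\phi_{k_i}}=\mu_{k_i+1}$. That density is bounded below by (6), and its integral is at most $1$. The sub-mean value inequality then bounds $\zeta_i$ locally from above. So $\zeta_i$ converges to a nowhere vanishing holomorphic function.

The isomorphisms $\mathcal O(1)\cong-mK_{X_i}$ thus converge to an isomorphism on $Y_{\rm reg}$, which extends to $Y$ by normality. The measure $e^{-\phi_{FS}}$ on $Y_{\rm reg}$ has finite mass by Fatou's lemma, so $Y$ is log terminal [BBEGZ, Lemma 3.2]. Hence $Y$ is $\mathbb Q$-Fano.

The densities of all the $\mu_{k_i+j}$ are now locally bounded. Together with (6), this gives $c\,\omega_{FS}\le\omega_{k_i+j}\le C\omega_{FS}$ locally, so the local potentials are bounded in $C^{1,\gamma}$. A solution of the complex Monge–Ampère equation with bounded Laplacian and positive Hölder right-hand side satisfies interior $C^{2,\gamma}$ estimates [Wa]. Apply this, and then Schauder estimates, to $\omega_{k+1}^n=Ve^{-\phi_k}$. We obtain smooth convergence on $Y_{\rm reg}$ to metrics $\psi_j$ with $\eta_{j+1}^n=Ve^{-\psi_j}$.

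Each $\psi_j$ extends to a bounded psh metric on $Y$. Mixed Monge–Ampère measures of bounded metrics do not charge $Y_{\rm sing}$, and $\deg Y=\deg X_i$. So each $\eta_j^p\wedge\eta_{j-1}^{n-p}$ has mass $V$ on $Y_{\rm reg}$, and no mass is lost in the limit. This proves the convergence in (4), and also
$$a_{k_i+j}\to V^{-1}\int(\psi_j-\psi_{j-1})\,\eta_j^n.$$
If $e_{k_i+j}\to0$, the last integral vanishes. Since $V^{-1}\int e^{-(\psi_j-\psi_{j-1})}\eta_j^n=1$, equality in Jensen's inequality gives $\psi_j=\psi_{j-1}$.

By (e), orthonormal bases converge on $Y_{\rm reg}$. Their limits extend to $Y$, and they are orthonormal because no mass is lost. They are bases because $h^0(Y,-pmK_Y)=h^0(X,-pmK_X)$, by flatness and Kawamata–Viehweg vanishing. This proves item 5.

*Step 2: distances.* Fix $j$, and write $\eta=\eta_j$. Let $q=\log\sum|F_a|_{FS}^2\le0$, where the $F_a$ are homogeneous equations of $Y_{\rm sing}$ of a common degree. Put
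$$q_t=\max(q,-2t),\qquad \chi_t=\min(1,\,2+q_t/t).$$
(If $Y$ is smooth, take $\chi_t=1$.) Then $\chi_t$ has compact support in $Y_{\rm reg}$ and equals $1$ on any given compact subset for large $t$. Since $C\omega_{FS}+dd^cq_t\ge0$, integration by parts on a resolution gives
$$\int|\nabla\chi_t|^2\eta^n\le\frac C{t^2}\int(-q_t)(C\omega_{FS}+dd^cq_t)\wedge\eta^{n-1}\le\frac Ct .$$

Use the graphs of Step 1 to identify compact subsets of $Y_{\rm reg}$ with subsets of $X_i$. Let $\delta_i$ be the distance of $\omega_{k_i+j}$ and $\delta$ the length distance of $(Y_{\rm reg},\eta)$. Smooth convergence gives $\limsup\delta_i(x,y)\le\delta(x,y)$.

For the reverse inequality, transplant $F=\chi_t\min(\delta(x,\cdot),\delta(x,y))$ to $X_i$ and extend it by zero. Then
$$\int(|\nabla F|-1)_+\,d\mu_{k_i+j}\le Ct^{-1/2}+o(1).$$
The segment inequality [CC, Theorem 2.11] bounds the mean, over pairs of points, of the integral of a function $w\ge0$ along a minimal geodesic by $C_n\,d\int w\,d\mu$. Given small neighbourhoods $U,U'$ of $x,y$, it yields $x'\in U$ and $y'\in U'$ with
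$$|F(x')-F(y')|\le\delta_i(x',y')+C_{U,U'}\bigl(t^{-1/2}+o(1)\bigr).$$
Let $i\to\infty$, then $t\to\infty$, and then shrink $U,U'$. This gives $\delta(x,y)\le\liminf\delta_i(x,y)$.

The complement in $X_i$ of a large compact subset of $Y_{\rm reg}$ has small volume. By (a), that compact subset is $\varepsilon$-dense. This proves item 3.

*Step 3: continuity.* By (6), the inclusion of $Y_{\rm reg}$ extends to a continuous surjection $\pi$ from the completion $Z=(Y,\eta_j)$ to $Y$. We show that $\pi$ is injective.

Apply (f) at the steps $k_i+j$. It gives an exponent $m'$ and an injective map $\pi':Z\to\mathbb P_{m'}$. On $Y_{\rm reg}$, this map is defined by limit sections $t_a$ of $-m'K$ with $c\le\sum|t_a|^2e^{-m'\psi_j}\le C$. The powers $t_a^m$ extend to sections of $\mathcal O_Y(m')$ without common zeros. Near a point where $t_0^m\neq0$, the ratios $t_a/t_0$ are bounded and holomorphic on $Y_{\rm reg}$, so they extend by normality. Thus $\pi'$ factors through $\pi$, and $\pi$ is a homeomorphism.

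The uniform Lipschitz bounds for $f_{i,j}$ now give item 2 and the continuity of $\psi_j$.

*Step 4: the family.* The Hilbert point of $Y$ lies in the closure of the projective linear orbit of $X$. Choose a curve through this point whose general point lies in the orbit. After a finite base change we obtain a flat family that is trivial away from the special fibre $Y$.

The total space is normal, because the fibres are. After shrinking the curve, $-mK$ and $\mathcal O(1)$ agree off the special fibre. That fibre is a principal prime divisor, so they agree everywhere. This proves item 1. ∎

## 5. Proof of Theorem B, parts 1 and 2

We use the following results.

* **(K1)** If $X$ is K-semistable, the Ding functional $-E(\phi)-\log\int e^{-\phi}$ is bounded below [Li].
* **(K2)** A $\mathbb Q$-Fano variety with a KE metric is K-polystable [Be]. The metric is unique up to automorphisms [BBEGZ, Theorem 5.1].
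* **(K3)** If $X$ is K-semistable, every K-polystable degeneration in the sense of Proposition 4.1 is S-equivalent to $X$ [BX, Theorem 1.1]. It is therefore the unique K-polystable degeneration of $X$ [LWX].
* **(K4)** K-semistability is open in $\mathbb Q$-Gorenstein families of $\mathbb Q$-Fano varieties [BLX].

**Part 2.** The Ding functional of $\phi_k$ is $-E(\phi_k)$. So (K1) gives $\sum e_k<\infty$, and $e_k\to0$. Hence $d_k$ is bounded and every sequence is tame.

By Proposition 4.1, every sequence has a subsequence converging to a KE degeneration $(Y,\eta)$, with $\psi_j$ independent of $j$. By (K2) and (K3), the isometry class of $(Y,\eta)$ does not depend on the subsequence. So the whole sequence converges.

Item 2 of the proposition, for $j=0$ and $j=-1$, gives $\|u_k\|_\infty\to0$. It follows that $\|\phi_k-\phi_0\|_\infty=o(k)$.

Suppose $\|\phi_{k_i}-\phi_0\|_\infty$ is bounded along some sequence. Then the norms $\|\cdot\|_{k_i}$ are uniformly equivalent to a fixed norm. The orthonormal bases subconverge to a basis of $H^0(X,-mK_X)$, so $Y\cong X$. Thus $X$ has a KE metric.

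**Part 1.** By [DR], $h_k^*\omega_k$ converges smoothly to a KE form $\omega$ for some automorphisms $h_k$. The iteration commutes with automorphisms. It therefore suffices to prove exponential convergence for initial data close to $\omega$.

Let $\mathcal B$ be the space of $C^{2,\gamma}$ functions of mean zero for $\omega$. One step of the iteration is the map $T$ defined by
$$(\omega+dd^cTf)^n=V e^{-f}\omega^n\Big/\!\int e^{-f}\omega^n.$$
By the inverse function theorem, $T$ is smooth near $0\in\mathcal B$, and $DT(0)=(-\Delta)^{-1}$.

By the Lichnerowicz–Matsushima theorem, the nonzero eigenvalues of $-\Delta$ are at least $1$, and $\nabla v$ is real holomorphic for $v\in\mathcal N=\ker(\Delta+1)$. The potentials of $\exp(\nabla v)^*\omega$, for small $v\in\mathcal N$, form a manifold of fixed points of $T$ tangent to $\mathcal N$.

The restriction $L$ of $DT(0)$ to $\mathcal N^\perp$ has spectral radius less than $1$. Choose an equivalent norm with $\|L\|<\theta<1$. Take coordinates $(p,q)\in\mathcal N\oplus\mathcal N^\perp$, tangent to the linear ones, in which the fixed manifold is $\{q=0\}$. Then
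$$T(p,q)=(p,Lq)+O\bigl((|p|+|q|)\,|q|\bigr).$$
For small initial data, induction gives $|q_k|\le\theta^k|q_0|$ and $|p_{k+1}-p_k|\le\theta^k|q_0|$. So the orbit converges exponentially in $C^{2,\gamma}$ to a KE potential.

Near that potential, $T$ is Lipschitz from $C^{r,\gamma}$ to $C^{r+2,\gamma}$ for every $r$. This gives the higher norms. ∎

## 6. Proof of Theorem B, part 3

Let $X$ be K-unstable. By Proposition 4.1, (K2) and (K4),
$$\text{no tame sequence satisfies } e_{k_i}\to0. \tag{7}$$

Suppose $\liminf\bar e_N=0$. Averaging $\sum_{|j|\le i}e_{k+j}$ over $k\in[N/3,2N/3]$ then produces $k_i\to\infty$ with $\sum_{|j|\le i}e_{k_i+j}\to0$. This contradicts (7). Hence $\|\phi_N-\phi_0\|_\infty\ge N\bar e_N\ge cN$ for large $N$. The upper bound follows from Theorem A.

It remains to construct the mean solitons. For the flow, Chen, Sun and Wang [CSW] filter the anticanonical ring by growth rates of norms. We obtain a grading of the limit ring from Oseledets' theorem.

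### An invariant measure

Let $m$ range over the integers for which $-mK_X$ is very ample, and fix orthonormal bases at every step. Let $G_{k,m}$ be the matrix that converts the coordinates of a section at step $k$ into its coordinates at step $k+1$. Let $\Gamma_{k,m}$ be the image of $(\iota_{k,m},\log\rho_{k,m})$ in $\mathbb P_m\times[-\infty,\infty]$. Put
$$x_k=\bigl((X,\omega_k),\ e_k,\ (G_{k,m},\Gamma_{k,m})_m\bigr)\qquad(k\ge2),$$
and $x_k=x_2$ for $k<2$.

These points lie in a Polish space $\mathcal P$. It is the product of the Gromov–Hausdorff space, $[0,\infty)$, countably many general linear groups, and countably many compact spaces of closed sets. By Lemma 3.1 and (5), the set $\{x_k:b_k\le B\}$ is relatively compact for each $B$.

Let $\sigma$ be the shift on $\mathcal P^{\mathbb Z}$ and $\mathbf x=(x_k)$. By the bound (4) and Markov's inequality, each coordinate marginal of
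$$P_N=\frac1N\sum_{k=1}^N\delta_{\sigma^k\mathbf x}$$
is tight. So $(P_N)$ is tight.

Let $P$ be any weak limit along a sequence $N\to\infty$. It is shift-invariant. Write a point of $\mathcal P^{\mathbb Z}$ as
$$z=\bigl(Z_j,\ \hat e_j,\ (\hat G_{j,m},\hat\Gamma_{j,m})_m\bigr)_{j\in\mathbb Z}.$$
By (4), $\hat e_0$ is $P$-integrable. Each $z\in\operatorname{supp}P$ is a limit of $\sigma^{k_i}\mathbf x$ with $k_i\to\infty$, and any such sequence is tame.

Let $\beta_{j,m}\in[0,\infty]$ be the maximum of the absolute value of the last coordinate on $\hat\Gamma_{j,m}$. The inequalities (5) pass to the limit. They show that $\log\|\hat G_{0,m}^{\pm1}\|$ is integrable. They also show that the set $\{\beta_{0,m}<\infty\}$ is invariant, and that $\beta_{1,m}-\beta_{0,m}$ is integrable on it.

For $P$-almost every $z$, the following hold simultaneously for all $m$.

**(i)** There are $j_l\to\infty$ with $\sigma^{j_l}z\to z$. This is Poincaré recurrence.

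**(ii)** We have $\hat e_j=o(|j|)$ and $\frac1J\sum_{j=1}^J\hat e_j\to\bar e>0$. This is Birkhoff's theorem. The limit is positive because $\hat e_0>0$ on $\operatorname{supp}P$, by (7).

**(iii)** If $\beta_{0,m}<\infty$, then $\beta_{j,m}=o(|j|)$. Indeed, by Birkhoff's theorem $\beta_{j,m}/j$ has a common limit as $j\to\pm\infty$, and (i) forces it to be zero.

**(iv)** There is a finite splitting $\bigoplus_\lambda W_{m,\lambda}$ of the coordinate space such that the cocycle $\hat G_m^{(j)}$ generated by the $\hat G_{j,m}$ satisfies
$$|\hat G^{(j)}_mv|^2=e^{o(|j|)}\sum_\lambda e^{2\lambda j}|v_\lambda|^2\qquad(j\to\pm\infty), \tag{8}$$
uniformly in $v=\sum v_\lambda$. This is the two-sided Oseledets theorem, together with the subexponential decay of angles between the summands [Ar].

Fix such a point $z\in\operatorname{supp}P$ and a sequence $\sigma^{k_i}\mathbf x\to z$. Let $m$, $Y$ and $(\psi_j)$ be given by Proposition 4.1. Then $Z_0=(Y,\eta_0)$, $\hat e_j=E(\psi_j)-E(\psi_{j-1})$ and $\beta_{0,m}<\infty$. We show that $(\psi_j)$ is a mean soliton.

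### Drift

Let $R_p=H^0(Y,-pmK_Y)$, with the norms $\|\cdot\|_j$ defined by $\psi_j$. By item 5 of Proposition 4.1, formula (8) describes these norms. It gives a splitting $R_p=\bigoplus_\lambda R_{p,\lambda}$, where
$$R_{p,\lambda}=\{s:\ \log\|s\|_j\le\lambda j+o(|j|)\ \text{ as }j\to+\infty\text{ and as }j\to-\infty\}.$$
Indeed, the condition at $+\infty$ excludes components with larger exponent, and the condition at $-\infty$ excludes components with smaller exponent.

By (e) and Lemma 3.1, for $s\in R_p$ and $s'\in R_{p'}$,
$$\|ss'\|_j\le C_p(1+\hat e_j)^{n/2}\|s\|_j\|s'\|_j .$$
With (ii), this gives $R_{p,\lambda}R_{p',\lambda'}\subset R_{p+p',\lambda+\lambda'}$.

Multiplication by $e^{-\lambda t}$ on $R_{p,\lambda}$ is therefore a one-parameter group of automorphisms of the graded ring $\bigoplus R_p$. It induces a flow $g_t$ on $Y$, with generator $\xi$. Two lifts of a flow to a line bundle differ by a character. So the natural pullback acts on $R_{1,\lambda}$ by $g_t^*s=e^{(\kappa-\lambda)t}s$, for one constant $\kappa\in\mathbb C$.

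Let $(\sigma_a)$ be a union of bases of the spaces $R_{1,\lambda}$, with exponents $\lambda_a$. Let $\rho_j$ be the Bergman function of $R_1$ for $\psi_j$. By (8), uniformly on $Y$,
$$m\psi_j+\log\rho_j=\log\sup_{s\ne 0}\frac{|s|^2}{\|s\|_j^2}=\log\sum_ae^{-2\lambda_aj}|\sigma_a|^2+o(|j|).$$
By (iii), $\log\rho_j=o(|j|)$. Also $m\,g_j^*\psi_0=\log\sum|g_j^*\sigma_a|^2+O(1)$. Hence
$$\psi_j=g_j^*\psi_0-\frac{2\operatorname{Re}\kappa}m\,j+o(|j|).$$

Both $e^{-\psi_j}$ and $e^{-g_j^*\psi_0}$ have mass $1$, so $\operatorname{Re}\kappa=0$. This is the drift property. Applying $E$ and dividing by $j$ gives $\operatorname{Fut}(\xi)=\bar e>0$.

### Recurrence

Let $\mathbf s_j$ be the limit orthonormal basis of $R_1$ at time $j$, let $\iota_j$ be its embedding, and put $Y_j=\iota_j(Y)$. By items 2 and 5 of Proposition 4.1, $\hat\Gamma_{j,m}$ is the graph over $Y_j$ of the continuous function $\log\rho_j\circ\iota_j^{-1}$.

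By (i), $\hat\Gamma_{j_l,m}\to\hat\Gamma_{0,m}$. In particular $Y_{j_l}\to Y_0$ as sets. The degrees agree and $Y_0$ is irreducible, so the convergence also holds in the Chow variety.

All the $Y_j$ lie in one orbit of the projective linear group. An orbit of an algebraic group is locally closed, and the orbit map is open onto it. So there are matrices $B_l\to I$ with $B_lY_0=Y_{j_l}$. Put
$$h_l=\iota_{j_l}^{-1}\circ B_l\circ\iota_0\in\operatorname{Aut}Y.$$
Then $h_l^*\mathbf s_{j_l}$ is a constant multiple of $B_l\mathbf s_0$. Convergence of the graphs gives $\log\rho_{j_l}\circ h_l\to\log\rho_0$ uniformly.

Since $m\psi_j=\log|\mathbf s_j|^2-\log\rho_j$, the difference $h_l^*\psi_{j_l}-\psi_0$ is a constant plus a uniformly small function. The constant tends to zero, because both volume forms have mass $1$. This is the recurrence property.

### Conclusion

We have shown that $Z_0\in\mathcal S$ almost surely, for every limit measure $P$. The set $\{z:d_{GH}(Z_0,\mathcal S)\ge\varepsilon\}$ is closed, and it is null for every such $P$. By tightness and the portmanteau theorem, its $P_N$-measure tends to zero. ∎

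## 7. Proof of Theorem C

Choose $r,R>0$ with $B_r\subset A\subset B_R$. Let $\lambda_A$ be the uniform probability measure on $A$ and $h_A$ the support function of $A$. Unless stated otherwise, constants depend only on $A$.

In (1), $\nabla\phi_{k+1}$ is the Brenier map from $e^{-\phi_k}dx$ to $\lambda_A$. By [CF, Theorem 1], it is a diffeomorphism $\mathbb R^n\to A$, and $\phi_{k+1}$ has two more Hölder derivatives than $\phi_k$.

**Lemma 7.1.** *Let $\mu$ be a log-concave probability measure with a positive density. Let $\psi$ be convex, with $\psi(0)=\min\psi=0$ and $(\nabla\psi)_*\mu=\lambda_A$. Then $\int|x|\,d\mu\le C\int\psi\,d\mu$.*

*Proof.* The statement is invariant under the rescaling $\psi(tx)/t$. If it fails, there are $\mu_i,\psi_i$ with $\int|x|\,d\mu_i=1$ and $\int\psi_i\,d\mu_i\to0$.

The $\psi_i$ are $R$-Lipschitz, so a subsequence converges locally uniformly to some $\psi\ge0$ with $\psi(0)=0$. By Borell's results [Bo], the $\mu_i$ have bounded second moments and subconverge to a log-concave measure $\mu$. This measure is absolutely continuous on the affine hull of its convex support $K$. Thus $\int|x|\,d\mu=1$, and $\psi=0$ on $K$.

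The transport plans converge to a coupling of $\mu$ and $\lambda_A$ supported in the graph of $\partial\psi$. At a relative interior point of $K$, every subgradient of $\psi$ is orthogonal to $K-K$. Since $\lambda_A$ charges no proper subspace, $K$ is a single point $x_0$, and $|x_0|=1$. Then $A\subset\partial\psi(x_0)$, which gives $\psi(0)\ge r$. This is a contradiction. ∎

Put
$$m_k=\min\phi_k,\qquad L_k=\int|x-c_k|\,e^{-\phi_{k-1}},\qquad a_k=\int(\phi_k-\phi_{k-1})\,e^{-\phi_{k-1}}\ge0.$$
Since $\phi_k$ is $R$-Lipschitz and $\int e^{-\phi_k}=1$, we have $m_k\ge-C$. For $k\ge1$, the Legendre transform $v_k=\phi_k^*$ satisfies
$$0\le v_k(y)+m_k-\langle c_k,y\rangle\le\langle y,\nabla v_k(y)-c_k\rangle. \tag{9}$$
The right side has $\lambda_A$-mean at most $RL_k$, so $v_k$ is integrable.

**Lemma 7.2.** *Every orbit of (1) satisfies $\liminf_km_k\le C$.*

*Proof.* The maximal entropy inequality for a given first moment yields
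$$m_{k-1}\le\int\phi_{k-1}e^{-\phi_{k-1}}\le C+n\log L_k.$$
By Lemma 7.1,
$$L_k\le C\int(\phi_k-m_k)\,e^{-\phi_{k-1}}\le C(a_k+C+n\log L_k).$$
Hence $L_k\le C(1+a_k)$ and $m_{k-1}\le C+n\log(1+a_k)$. It suffices to bound $\liminf a_k$.

Let $k\ge2$. Testing the supremum that defines $v_{k-1}(y)$ at $x=\nabla v_k(y)$ gives
$$v_k-v_{k-1}\le(\phi_{k-1}-\phi_k)\circ\nabla v_k.$$
The map $\nabla v_k$ pushes $\lambda_A$ forward to $e^{-\phi_{k-1}}dx$. Therefore
$$a_k\le\int(v_{k-1}-v_k)\,d\lambda_A,\qquad\int e^{v_k-v_{k-1}}d\lambda_A\le1.$$

The second inequality gives $\int(v_N)_+\,d\lambda_A\le M$, where $M=N+\int(v_1)_+\,d\lambda_A$. By convexity, $v_N\le CM$ on $B_{r/2}$. Thus $\phi_N(x)\ge\frac r2|x|-CM$.

Average this bound with $\phi_N\ge m_N$ and use $\int e^{-\phi_N}=1$. This gives $m_N\le CM$, and then $|c_N|\le CM$. By (9), $v_N\ge-CM$ on $A$. Consequently
$$\sum_{k=2}^Na_k\le\int(v_1-v_N)\,d\lambda_A\le CM.$$
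Divide by $N$ and let $N\to\infty$. ∎

### Uniform bounds

Let $\mathcal K$ be the set of convex functions $\varphi$ with $0\le\varphi\le h_A$ and $\int e^{-\varphi}<\infty$. We use the norm $\sup|\varphi|/(1+|x|^2)$, which induces locally uniform convergence on $\mathcal K$. Put
$$\mathcal K_L=\{\varphi\in\mathcal K:\varphi\ge1\text{ on }|x|=L\},\qquad\mathcal U_L=\{\varphi\in\mathcal K:\varphi>1\text{ on }|x|=L\}.$$
Both sets are convex. The first is compact, the second is open in $\mathcal K$, and $\mathcal K_L\subset\mathcal U_{2L}$. The $\mathcal U_L$ increase to $\mathcal K$.

Define $T\varphi$ by taking the Brenier potential from $e^{-\varphi}/\int e^{-\varphi}$ to $\lambda_A$ and translating its graph so that its lowest point is the origin. The Brenier potential is unique up to a constant, $R$-Lipschitz, strictly convex and coercive. So both $T:\mathcal K\to\mathcal K$ and the translation vector depend continuously on $\varphi$. The functions $\varphi_k=\phi_k(\cdot+c_k)-m_k$ form an orbit of $T$.

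The convex set $\{\varphi_k\le1\}$ contains $B_{1/R}$ and has volume at most $e^{m_k+1}$. Its diameter is therefore bounded in terms of $m_k$. By Lemma 7.2, there is $L_0$ such that every orbit of $T$ visits $\mathcal U_{L_0}$ infinitely often.

By continuity, for each compact $Q\subset\mathcal K$ there is $q(Q)$ such that every point of $Q$ enters $\mathcal U_{L_0}$ at some time in $[1,q(Q)]$. It follows that
$$Q_0=\bigcup_{0\le j\le q(\mathcal K_{L_0})}T^j\mathcal K_{L_0}$$
is compact and forward invariant, and that $T^jQ\subset Q_0$ for $j\ge q(Q)$.

Every orbit is thus relatively compact in $\mathcal K$. This gives the bounds of Theorem C. It also bounds $m_k$ and $L_k$ along the orbit.

### A fixed point

We use Horn's theorem [Ho]. Let $S_0\subset S_1\subset S_2$ be convex subsets of a Banach space, with $S_0,S_2$ compact and $S_1$ open in $S_2$. Let $T$ be continuous on $S_2$. If $T^jS_1\subset S_2$ for $1\le j<q$ and $T^jS_1\subset S_0$ for $q\le j<2q$, then $T$ has a fixed point in $S_0$.

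Choose $L$ with $Q_0\subset\mathcal K_L$. Take $S_0=\mathcal K_L$, $S_1=\mathcal U_{2L}$ and $q=q(\mathcal K_{2L})$. Take $S_2=\mathcal K_{L'}$ large enough to contain $T^j\mathcal K_{2L}$ for $0\le j\le q$. The resulting fixed point, after adding a constant, solves (2). It is smooth by repeated use of [CF].

### Toric manifolds

Let $A$ be the interior of the polytope of $-K_X$. On the open orbit, the torus-invariant Ricci iteration is (1), up to normalizing constants, and $e_k=\int(v_{k-1}-v_k)\,d\lambda_A$ [Hu, §4]. By (9) and the bounds just proved, $e_k$ is bounded. Lemmas 3.1 and 3.2 then bound $d_k$ and $\|u_k\|_\infty$.

The solution of (2) defines a psh metric $\phi$ on $-K_X$ of full Monge–Ampère mass. After adding a constant, it satisfies $(dd^c\phi)^n=Ve^{-g^*\phi}$, where $g$ corresponds to translation by $a$. It remains to prove that $\phi$ is smooth on all of $X$.

Metrics of full mass have zero Lelong numbers [GZ]. By Skoda's theorem, the density of $e^{-g^*\phi}$ therefore lies in every $L^p$. Kołodziej's theorem [Ko] provides a continuous solution with this density, and solutions of full mass are unique up to constants [Di]. So $\phi$ is continuous.

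Approximate $g^*\phi$ uniformly by smooth positively curved metrics $\psi^l$ with $\int e^{-\psi^l}=1$, and solve $(\omega^l)^n=Ve^{-\psi^l}$ with $\omega^l=\omega_0+dd^cf^l$. Then $\operatorname{Ric}\omega^l>0$, and the oscillation of $f^l$ is uniformly bounded by [Ko]. The Chern–Lu inequality gives
$$\Delta_{\omega^l}\bigl(\log\operatorname{tr}_{\omega^l}\omega_0-Cf^l\bigr)\ge\operatorname{tr}_{\omega^l}\omega_0-Cn,$$
with $C$ depending on $\omega_0$. The maximum principle and the bound on the volume forms make the $\omega^l$ uniformly equivalent to $\omega_0$.

By uniqueness, their limit is $dd^c\phi$. The regularity argument in Step 1 of Proposition 4.1 now shows that $\omega=dd^c\phi$ is a smooth Kähler form. Its equation says $\operatorname{Ric}\omega=g^*\omega$. ∎
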